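\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ih}{\tfrac{i}{\hbar}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\form}[1]{[\![#1]\!]}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2.}}
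\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\curl}{curl}

\title[From Pauli--Fierz to relativistic Vlasov--Maxwell]{The Relativistic Vlasov--Maxwell System as a Limit of Many-Fermion Pauli--Fierz Dynamics with Ultraviolet Cutoff beyond the Compton Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the three-dimensional relativistic Vlasov--Maxwell system, with no regularization, from the dynamics of $N$ semi-relativistic spin-$\frac12$ fermions that interact through the exact Coulomb potential and the quantized radiation field. The limit is $N\to\infty$ with $\hbar\sim N^{-1/3}$. The ultraviolet cutoff may diverge at any rate $\Lambda=o(N^{2/3})$. Thus $1/\Lambda$ may be far smaller than both the interparticle distance and the Compton wavelength, and the vacuum fluctuations of the Lorentz force may diverge. For arbitrary initial states of bounded energy per particle, every limit of the dynamics is a superposition of global weak solutions. We also prove weak--strong uniqueness for these solutions. For smooth data of any size, this gives convergence to the classical solution at all times, with convergence of the radiation field in the energy norm.
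\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Context}

\subsubsection*{The relativistic Vlasov--Maxwell system}
Write $\omega(v)=\sqrt{1+|v|^2}$ and $\hat v=v/\omega(v)$. A collisionless plasma with one species is described by
\begin{equation}\label{VM}
\begin{cases}
\partial_tf+\hat v\cdot\nabla_xf+(E+\hat v\times B)\cdot\nabla_vf=0,\\
\partial_tE=\curl B-J,\quad \partial_tB=-\curl E,\quad \nabla\cdot E=\rho,\quad\nabla\cdot B=0,
\end{cases}
\end{equation}
where $x,v\in\rr^3$, $\rho=\int f\dd v$ and $J=\int\hat vf\dd v$. Its energy is
\[
\cH=\iint\omega f\dd x\dd v+\tfrac12\|E\|_2^2+\tfrac12\|B\|_2^2 .
\]
By a \emph{weak solution} we mean a distributional solution of the Cauchy problem with $0\le f\in L^\infty_t(L^1\cap L^\infty)$ and $\cH\in L^1_{\rm loc}[0,\infty)$. Global weak solutions were constructed by DiPerna and Lions \cite{DL}; see also \cite{Rein}.

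We call a datum \emph{smooth} if $0\le f^{\rm in}\in C_c^\infty$ has mass one and $E^{\rm in},B^{\rm in}\in C_b^\infty\cap L^2$ satisfy the two constraints. Glassey and Strauss \cite{GS} showed that classical solutions persist while the momenta stay bounded. By the recent result \cite[Theorem 1.1]{OAI}, every smooth datum has a unique global smooth solution, with $f$ compactly supported on bounded time intervals and $E,B\in C_tL^2_x$. This solution conserves energy. By Kirchhoff's formula, its fields and their gradients are bounded on bounded time intervals. We use \cite{OAI} only to know that the lifespan is infinite.

\subsubsection*{The semi-relativistic Pauli--Fierz Hamiltonian}
The Hilbert space is $\bigwedge^NL^2(\rr^3;\mathbb C^2)\otimes\mathcal F$, where $\mathcal F$ is the Fock space of transverse photons. We normalize the vector-valued annihilation operators by
\[
[b_l(k),b_n^*(k')]=\frac{\hbar|k|}{N}P^\perp_{ln}(k)\,\delta(k-k'),\qquad P^\perp(k)=1-\frac{k\otimes k}{|k|^2}.
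\]
Fix a real radial $\kappa\in C_c^\infty(\rr^3)$ with $\kappa(0)=1$, and let $c_0=(16\pi^3)^{-1/2}$. The vector potential in the Coulomb gauge and the field energy per particle are
\[
A(x)=c_0\int\frac{\kappa(k/\Lambda)}{|k|}\big(b(k)e^{ik\cdot x}+b^*(k)e^{-ik\cdot x}\big)\dd k,\qquad \cE=\int b^*(k)\cdot b(k)\dd k .
\]
With $p=-i\hbar\nabla$, the Pauli matrices $\sigma$ and $V(x)=1/(4\pi|x|)$, we set
\begin{equation}\label{H}
H=\sum_{j=1}^N\omega(S_j)+\frac1N\sum_{i<j}V(x_i-x_j)+N\cE,\qquad S_j=\sigma_j\cdot(p_j-A(x_j)).
\end{equation}
This is the many-body form of the operator studied in \cite{MS,KMS}. A state evolves by $\Psi_{N,t}=e^{-itH/\hbar}\Psi_N$. Throughout, $n_0>0$ is fixed and
\begin{equation}\label{scaling}
N\hbar^3=n_0,\qquad\Lambda\to\infty,\qquad\tau:=\hbar^2\Lambda\to0 .
\end{equation}
The last condition reads $\Lambda=o(N^{2/3})$. If lengths are measured in Compton wavelengths, \eqref{H} has charge $e^2=1/(N\hbar)$ and contains photons of energy up to $\hbar\Lambda$ times the rest energy. The product $e^2N^{2/3}$ is fixed, as in the Chandrasekhar limit of Lieb and Yau \cite{LY}.

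\subsubsection*{Semiclassical and mean-field limits}
Vlasov equations with smooth pair forces were obtained from fermionic dynamics by Narnhofer and Sewell \cite{NS} and Spohn \cite{Spohn}. Singular forces are treated in \cite{CLS}, and the passage from Hartree or Hartree--Fock dynamics to Vlasov--Poisson in \cite{LP,LaS}. Our starting point is the paper of Chong and You \cite{CY}, who carry out this last step in a prescribed nonuniform magnetic field. Chen and Stegm\"uller \cite{CS} start from $N$ fermions in a prescribed field, with a regular pair potential.

In a plasma, the magnetic field is also generated by the particles. The closest earlier works on this problem are those of Leopold and Saffirio \cite{LeS} and Leopold \cite{Leo}. They start from the spinless non-relativistic Pauli--Fierz model, near Slater determinants with a semiclassical commutator structure. They obtain a regularized Vlasov--Maxwell system for charges of fixed size, with explicit rates. Ben Porat \cite{BP} derives the Euler--Maxwell equations from the unregularized Maxwell--Schr\"odinger equations. For classical particles, regularized systems were derived in \cite{EKR,Golse}, and Lazarovici \cite{Laz} obtained \eqref{VM} from rigid charges of radius $N^{-\delta}$ with $\delta<1/12$.

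The difficulty in the range \eqref{scaling} is that the quantized electric and magnetic fields have vacuum fluctuations of size $(\hbar\Lambda)^2$. These diverge once $\Lambda\gg N^{1/3}$, so the force on a particle is not close to any classical force. We show that the excess is a time derivative, up to small errors. The reason is kinematic: a massive particle cannot emit or absorb a single photon. This is a quantum form of the nonresonance used in \cite{GS,BGP}. We exploit it through a normal form in the spirit of \cite{Shatah} and a dressing of observables in the spirit of the Gross--Nelson transformation \cite{Nelson}. The passage to the limit follows the Wigner measure approach of \cite{AN,FLS,AFH}.

\medskip\noindent The contents are as follows.
\begin{itemize}
\item The rest of this section defines the limit and states the results.
\item Section~\ref{sec:ws} proves weak--strong uniqueness for \eqref{VM}.
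\item Section~\ref{sec:est} collects the operator estimates.
\item Section~\ref{sec:hard} removes the high-frequency photons from the particle dynamics. This is the main step.
\item Section~\ref{sec:limit} passes to the limit.
\item The appendices treat the domain of $H$ and construct initial states.
\end{itemize}

\subsection{Observables and classical states}
Let $\mathsf T(\varphi)$ be the anti-Wick quantization of $\varphi(x,p)$. Let $\mathcal G$ be the space of transverse fields in $C_c^\infty(\rr^3\setminus\{0\};\mathbb C^3)$. The basic observables are
\[
M(\varphi)=\frac1N\sum_j\mathsf T(\varphi)_j,\qquad \phi(\gamma)=\int(\bar\gamma\cdot b+\gamma\cdot b^*)\dd k,\qquad W(\gamma)=e^{i\phi(\gamma)} .
\]
A \emph{classical state} is a pair $(\ff,\beta)$, where $\beta\in L^2(\rr^3;\mathbb C^3)$ is transverse and
\[
0\le\ff(x,p)\le f_{\max}:=\frac2{(2\pi)^3n_0},\qquad\iint\ff\le1 .
\]
It determines $A_\beta=2c_0\operatorname{Re}\int|k|^{-1}\beta e^{ik\cdot x}\dd k$ and
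\begin{equation}\label{dict}
\begin{gathered}
f(x,v)=\ff(x,v+A_\beta(x)),\qquad B=\curl A_\beta,\\
E=2c_0\operatorname{Re}\int i\beta e^{ik\cdot x}\dd k-\nabla V*\rho .
\end{gathered}
\end{equation}
We identify $(\ff,\beta)$ with $(f,E,B)$. Then $\cH=\iint\omega f+\frac12\int\rho\,V*\rho+\|\beta\|_2^2$.

\begin{definition}\label{def:conv}
Unit vectors $\Psi_N$ \emph{converge} to a random classical state $(\ff,\beta)$ if, for all $n\ge0$, $\varphi_i\in C_0(\rr^6)$ and $\gamma\in\mathcal G$,
\[
\ip{\Psi_N}{M(\varphi_1)\cdots M(\varphi_n)W(\gamma)\Psi_N}\longrightarrow\mathbb E\Big[e^{2i\operatorname{Re}\ip\gamma\beta}\prod_{i=1}^n\iint\varphi_i\ff\Big].
\]
\end{definition}

\subsection{Main results}
We begin with the result on the limit equation.

\begin{theorem}[Weak--strong uniqueness]\label{thm:ws}
Let $(\bar f,\bar E,\bar B)$ be the classical solution with a smooth datum, and let $\bar\cH$ be its energy. Let $(f,E,B)$ be a weak solution with the same datum. It may be random, with a deterministic bound on $\|f\|_\infty$. If $\mathbb E\,\cH(t)\le\bar\cH$ for almost every $t$, then $(f,E,B)=(\bar f,\bar E,\bar B)$ almost surely.
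\end{theorem}

The next theorem assumes nothing about the initial states except an energy bound.

\begin{theorem}[Limit for arbitrary states]\label{thm:weak}
Assume \eqref{scaling}. Let $\Psi_N$ be unit vectors with $e_0:=\limsup N^{-1}\ip{\Psi_N}{H\Psi_N}<\infty$. There are a subsequence and a random global weak solution $(f,E,B)$ of \eqref{VM} such that, for every $t\ge0$, the states $\Psi_{N,t}$ converge to $(f,E,B)(t)$ and $\mathbb E\,\cH(t)\le e_0$.
\end{theorem}

\begin{theorem}[Derivation of the Vlasov--Maxwell system]\label{thm:main}
Assume \eqref{scaling}. Suppose that $\Psi_N$ converges to a deterministic smooth datum of energy $\bar\cH$, and that $\limsup N^{-1}\ip{\Psi_N}{H\Psi_N}\le\bar\cH$. Let $(f,E,B)$ be the classical solution of \eqref{VM}, and let $\beta_t$ be its field amplitude. Then $\Psi_{N,t}$ converges to $(f,E,B)(t)$ for every $t\ge0$. Moreover, for all $\varphi\in C_0(\rr^6)$ and $r>0$,
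\begin{gather}
\Big\|\Big(M(\varphi)-\iint\varphi(x,v+A_{\beta_t}(x))f(t,x,v)\dd x\dd v\Big)\Psi_{N,t}\Big\|\to0,\label{c1}\\
\int\|(b(k)-\beta_t(k))\Psi_{N,t}\|^2\dd k\to0,\label{c2}\\
\int_{|x|\le r}\|(A(x)-A_{\beta_t}(x))\Psi_{N,t}\|^2\dd x\to0.\label{c3}
\end{gather}
\end{theorem}

\begin{remark}
Appendix~\ref{app:data} constructs such states for every smooth datum with $f^{\rm in}<f_{\max}$. The bound $f^{\rm in}\le f_{\max}$ is forced by the Pauli principle. Since $n_0$ is free, every smooth datum is covered.
\end{remark}

\begin{remark}[The range of cutoffs]
The exponent $2/3$ is optimal for Theorem~\ref{thm:main} as stated. Indeed, if \eqref{c2} holds, the commutation relations show that the integral in \eqref{c3} equals $c\tau^2+o(1+\tau)$ with $c>0$. We make no claim about \eqref{c1} alone for larger cutoffs. Our argument uses compactness and gives no rate.
\end{remark}

Throughout, $w(x)=\langle x\rangle^{-2}$, and $\vartheta$ is a smooth radial function with $\mathbf 1_{|\cdot|\le1}\le\vartheta\le\mathbf 1_{|\cdot|<2}$. Repeated vector indices are summed.

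\section{Weak--Strong Uniqueness: Proof of Theorem~\ref{thm:ws}}\label{sec:ws}

We use a modulated energy, in the sense of \cite{Brenier}, and correct it by the field that the particles carry with them. Fix $T>0$. Write $F=(E,B)$ and $\mathsf L=E+\hat v\times B$, and let $\delta f$, $\delta F$, $\delta\mathsf L$ be the differences from the classical solution.

\step1{Mass and transported test functions}
Test the Vlasov equation with $\vartheta(v/r)$. The magnetic term vanishes. The electric term is bounded by
\[
\frac Cr\|E\|_2\Big\|\int_{r\le|v|\le2r}f\dd v\Big\|_2\lesssim\|E\|_2\Big(\iint_{|v|\ge r}\omega f\Big)^{1/2},
\]
which tends to zero in $L^1(0,T)$. Hence mass is conserved.

The flow of the classical solution preserves volume, is Lipschitz, and changes $v$ by a bounded amount. Let $\psi$ have bounded support in $v$, and let $\psi_s$ be its transport by this flow, with $\psi_t=\psi$. Since $f$ is bounded in $L^3\cap L^\infty$,
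\begin{equation}\label{duhamel}
\Big|\iint\psi\,\delta f(t)\Big|=\Big|\int_0^t\!\!\iint f\,\delta\mathsf L\cdot\nabla_v\psi_s\Big|\lesssim\|\nabla_{x,v}\psi\|_{L^2+L^6}\int_0^t\|\delta F\|_2\dd s .
\end{equation}

\step2{The modulated energy}
Let $r_0$ bound $\omega$ on the support of $\bar f$ for $t\le T$. Let $\Theta$ be smooth and convex, with $\Theta(y)=0$ for $y\le0$ and $\Theta(y)=y-\frac12$ for $y\ge1$. For a constant $C_2$ chosen below and $t\le\min(T,1/C_2)$, put
\[
y=\omega(v)-r_0-C_2t,\qquad\theta=1-\Theta'(y),\qquad e=y-\tfrac12-\Theta(y).
\]
Both $\theta$ and $e$ vanish for $\omega\ge r_0+2$. Moreover $\nabla_ve=\theta\hat v$ and $\partial_te=-C_2\theta$. Define
\[
j=\int\theta\hat v\,\delta f\dd v,\qquad J'=\int(1-\theta)\hat vf\dd v,\qquad\mathcal M=\iint(1-\theta)f\ge\|J'\|_1 .
\]
Then $J-\bar J=j+J'$. Since the two masses are equal,
\[
\cH-\bar\cH=\iint\Theta(y)f+\tfrac12\|\delta F\|_2^2+\iint e\,\delta f+\ip{\delta F}{\bar F},
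\]
and the equations give
\[
\frac{\mathrm d}{\mathrm dt}\Big(\iint e\,\delta f+\ip{\delta F}{\bar F}\Big)=C_2\mathcal M+\int\delta E\cdot j-\int\bar E\cdot J' .
\]
Therefore
\begin{equation}\label{mod}
\tfrac12\|\delta F(t)\|_2^2\le\cH(t)-\bar\cH-(C_2-\|\bar E\|_\infty)\int_0^t\mathcal M-\int_0^t\!\!\int\delta E\cdot j .
\end{equation}

\step3{The bound field}
Let $\mathcal A(E,B)=(\curl B,-\curl E)$. The field of a unit charge in uniform motion is
\[
\mathsf K_v=(\mathsf e_v,\hat v\times\mathsf e_v),\qquad\mathsf e_v(x)=\frac{(1-|\hat v|^2)\,x}{4\pi(|x|^2-|\hat v\times x|^2)^{3/2}} .
\]
It solves $-\hat v\cdot\nabla\mathsf K_v=\mathcal A\mathsf K_v-(\hat v\delta_0,0)$. Put $F^{\rm b}=\int\theta\,\mathsf K_v*_x\delta f\dd v$ and $F^{\rm r}=\delta F-F^{\rm b}$. The Vlasov equations give
\begin{equation}\label{bound}
(\partial_t-\mathcal A)F^{\rm b}=-(j,0)+\varrho,\qquad(\partial_t-\mathcal A)F^{\rm r}=-(J',0)-\varrho,
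\end{equation}
where
\[
\varrho=\int\Big(\partial_t\theta\,\mathsf K_v*\delta f+\partial_{v_l}(\theta\mathsf K_v)*\big(\bar{\mathsf L}_l\,\delta f+\delta\mathsf L_l\,f\big)\Big)\dd v .
\]
The kernel $\mathsf K_v$ and its $v$-derivatives are smooth off the origin and homogeneous of degree $-2$. Convolution with them maps $L^2$ to $\dot H^1\cap L^6$. By duality and \eqref{duhamel},
\begin{equation}\label{bound2}
\|F^{\rm b}(t)\|_2\lesssim\int_0^t\|\delta F\|_2,\qquad\|\varrho(t)\|_2\lesssim\|\delta F(t)\|_2+\int_0^t\|\delta F\|_2 .
\end{equation}
Moreover, $\int\theta|\delta f|\dd v$ is bounded in $L^1\cap L^\infty$. Hence $F^{\rm b}$ is continuous in $x$ and $\|F^{\rm b}\|_\infty\le C_1$, where $C_1$ does not depend on $C_2$.

\step4{Conclusion}
Since $\mathcal A$ is skew-adjoint, \eqref{bound} yields
\[
\int\delta E\cdot j=-\frac{\mathrm d}{\mathrm dt}\Big(\tfrac12\|F^{\rm b}\|_2^2+\ip{F^{\rm r}}{F^{\rm b}}\Big)-\ip{(J',0)}{F^{\rm b}}+\ip{F^{\rm r}}\varrho .
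\]
This identity and the one in Step 2 are proved by mollifying in $x$. The limits exist because $j,\varrho\in L^2$, $J'\in L^1$, and $\bar E,F^{\rm b}$ are bounded and continuous.

Choose $C_2=C_1+\|\bar E\|_\infty$. Then \eqref{mod} and \eqref{bound2} give, for almost every $t$,
\[
\tfrac14\|\delta F(t)\|_2^2\le\cH(t)-\bar\cH+C\int_0^t\|\delta F\|_2^2 .
\]
Take expectations and apply Gr\"onwall's lemma. This gives $\delta F=0$, and then $\delta f=0$ by \eqref{duhamel}. Finitely many repetitions cover $[0,T]$.\qed

\section{Estimates for the Kinetic Energy and the Quantized Field}\label{sec:est}

Fix an energy level $e_*$, and let
\[
\cB=\{\Psi\in D(H):\|\Psi\|\le1,\ \|H\Psi\|\le e_*N\}.
\]
In this section and the next, $\Psi,\Psi'\in\cB$ and constants may depend on $e_*$. A one-particle operator without an index acts on particle $1$. We compute on the core described in Appendix~\ref{app:domain}.

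\subsection{The square root}
Put $\mu(\lambda)=\sqrt{\lambda^2-1}/(\pi|\lambda|)$ and $\nu(\lambda)=-i\lambda\mu(\lambda)$. Integrals in $\lambda$ run over $|\lambda|\ge1$ and are symmetric limits at infinity. In estimates we write $\lambda$ for $|\lambda|$. The substitution $u^2=\lambda^2-1$ gives
\begin{equation}\label{scalar}
\begin{gathered}
\xi(s):=\frac s{1+\omega(s)}=\int\frac{\mu\dd\lambda}{s-i\lambda},\qquad\omega(s)=1+s\xi(s)=1+\int\frac{\mu\,s^2\dd\lambda}{s^2+\lambda^2},\\
\frac{\omega(s)-\omega(s')}{s-s'}=\frac{s+s'}{\omega(s)+\omega(s')}=\int\frac{\nu\dd\lambda}{(s-i\lambda)(s'-i\lambda)} .
\end{gathered}
\end{equation}
Let $R=(S-i\lambda)^{-1}$ and $D_S[T]=\int\nu RTR\dd\lambda$. Then $[\omega(S),T]=D_S[[S,T]]$. Since $R=\frac i\lambda(1-SR)$,
\begin{equation}\label{DS}
D_S[T]=\xi(S)T-\int\mu\,RT\,SR\dd\lambda=T\xi(S)-\int\mu\,SR\,TR\dd\lambda .
\end{equation}
Also $\|SR\Phi\|\lesssim\lambda^{-1/2}\|\omega(S)^{1/2}\Phi\|$. With $\fS^r$ the Schatten classes, we obtain
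\begin{equation}\label{DS2}
\|D_S[T]\Phi\|\lesssim\|T\|\,\|\omega(S)^{1/2}\Phi\|,\qquad\|D_S[T]\|_{\fS^1}\lesssim\|T\|_{\fS^1}+\|ST\|_{\fS^1}.
\end{equation}

\subsection{The field}
We realize $\mathcal F$ as $L^2(\cQ)$, so that $A(x)$ is multiplication by a smooth random field. The norm in the fibre over a point of $\cQ$ is written $|\Phi|$, and $\Phi(x)$ is the value of $\Phi$ at $x_1=x$. An operator is \emph{fibered} if it is a function of $A$ with values in the one-particle operators. We have
\begin{equation}\label{bS}
[b(k),S]=-c_0\frac\hbar N\kappa(k/\Lambda)e^{-ik\cdot x}P^\perp(k)\sigma .
\end{equation}
A fibered operator $L$ is \emph{of type} $(\ell,\ell')$ if $\|L\|\lesssim\ell$ and its commutators with $b(k)$ and $b^*(k)$ have norm $\lesssim\ell'\hbar N^{-1}\mathbf 1_{|k|\lesssim\Lambda}$. By \eqref{bS}, the operators $R$, $SR$ and $\xi(S)$ are of types $(\lambda^{-1},\lambda^{-2})$, $(1,\lambda^{-1})$ and $(1,1)$.

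\begin{lemma}\label{lem:apriori}
We have
\[
\|\omega(S)^{1/2}\Psi\|+\|V(x_1-x_2)^{1/2}\Psi\|+\|\cE\Psi\|+\int\|\omega(S)^{1/2}b(k)\Psi\|^2\dd k\lesssim1 .
\]
\end{lemma}

\begin{proof}
All terms of $H$ are nonnegative. This bounds the first two terms and $\|\cE^{1/2}\Psi\|$. By \eqref{DS2} and \eqref{bS}, $\|[b(k),\sum_j\omega(S_j)]\Psi\|\lesssim\hbar\mathbf 1_{|k|\lesssim\Lambda}$. Hence
\[
e_*N\|\cE\Psi\|\ge\operatorname{Re}\ip{H\Psi}{\cE\Psi}\ge N\|\cE\Psi\|^2+N\!\int\|\omega(S)^{1/2}b(k)\Psi\|^2\dd k-C\hbar\Lambda^{3/2},
\]
and $\hbar\Lambda^{3/2}=o(N)$.
\end{proof}

For a multiplier $c$, let $U_c(x)=\int c(k)\cdot b(k)e^{ik\cdot x}\dd k$. Plancherel's theorem, the Cauchy--Schwarz inequality and the commutation relations give
\begin{equation}\label{U}
\begin{gathered}
\int\|U_c(x)\Phi\|^2\dd x\lesssim\|c\|_\infty^2\|\cE^{1/2}\Phi\|^2,\qquad\|U_c(x)\Phi\|\le\|c\|_2\|\cE^{1/2}\Phi\|,\\
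\|U_c(x)^*\Phi\|\le\|U_c(x)\Phi\|+C\hbar^2\big\||k|^{1/2}c\big\|_2\|\Phi\| .
\end{gathered}
\end{equation}
In the last two bounds, $x$ may be the position of a particle. Let $A_K$ be $A$ with the additional cutoff $\vartheta(k/K)$.

\begin{lemma}\label{lem:field}
For $1\le K\le\infty$, as quadratic forms,
\begin{gather*}
\|wA_K\|_4^4\lesssim(1+\cE)^2,\qquad\|wA_K\|_2^2+\|wA_K\|_4^2\lesssim1+\cE,\\
\|w(A-A_K)\|_2^2\lesssim K^{-2}\cE+\tau^2,\qquad\|w\nabla A_K\|_2^2\lesssim\cE+(\hbar K)^4 .
\end{gather*}
\end{lemma}

\begin{proof}
The $L^2$ bounds follow from \eqref{U}, using the pointwise bound for $|k|\le1$. Write a component of $A_K(x)$ as $U+U^*$. Then
\[
(U+U^*)^4\lesssim U^{*2}U^2+\tau^2U^*U+\tau^4 .
\]
To bound $\int w^4\|U(x)^2\Phi\|^2\dd x$ by $C\|\cE\Phi\|^2$, treat factors with $|k|\le1$ pointwise. For the rest, use Plancherel's theorem, the Cauchy--Schwarz inequality and $\sup_l\int\langle k\rangle^{-2}\langle l-k\rangle^{-2}\dd k<\infty$. The bound on $\|wA_K\|_4^2$ follows because the square root is operator monotone.
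\end{proof}

\subsection{The Pauli principle}
If $\Xi$ is antisymmetric, its one-particle density matrix in each fibre is at most $|\Xi|^2/N$. Thus, for antisymmetric $\Xi,\Xi'$ and fibered $T$, in each fibre
\begin{equation}\label{pauli}
|\ip{\Xi'}{T\Xi}|\le N^{-1}\|T\|_{\fS^1}|\Xi'||\Xi|,\qquad|T\Xi|\le N^{-1/r}\|T\|_{\fS^r}|\Xi|\quad(r\ge2).
\end{equation}
Up to constants, this remains true if one or two other particles are exempt from antisymmetry and $T$ depends on their positions. For $h\in C_c^\infty$, the integral kernels show that
\begin{equation}\label{HS}
\begin{gathered}
\|u(x)h(p)\|_{\fS^2}\lesssim\sqrt N\|u\|_2,\qquad\|u\,h(p)\,u'\|_{\fS^2}\lesssim\sqrt N\|wu\|_4\|u'/w\|_4,\\
\|u\,h(p)\,w\|_{\fS^2}\lesssim\sqrt N\|wu\|_2,\qquad\|[u,h(p)]w\|_{\fS^2}\lesssim\hbar\sqrt N\|w\nabla u\|_2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:annih}
Let $h\in C_c^\infty$, $q\ge1$ and $h_q=h(p/q)$. Let $L$ be of type $(\ell,\ell')$, and let $T$ be a fibered multiplication operator. For antisymmetric $\Xi$,
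\begin{equation}\label{point}
|(h_qTL\Xi)(x)|\lesssim\ell q^{3/2}\,\overline T(x)\,|\Xi|,
\end{equation}
where $\overline T^2$ is the convolution of $|T|^2$ with a rapidly decreasing approximate identity of width $\hbar/q$. Uniformly in $y\in\rr^3$,
\begin{multline}\label{annih}
\|U_c(x_1+y)h_qL\Psi\|\\
\lesssim\min\Big\{\ell q^{3/2}\|c\|_\infty,\ \|c\|_2\Big(\int\|Lb(k)\Psi\|^2\dd k\Big)^{1/2}\Big\}+\ell'\hbar^4\|c\|_1 .
\end{multline}
\end{lemma}

\begin{proof}
For each spin value, the left side of \eqref{point} is the norm of the contraction of $\Xi$ with $L^*T^*h_q^*\delta_x$. This function has norm $\lesssim\ell(q/\hbar)^{3/2}\overline T(x)$, and the contraction gains $N^{-1/2}$.

For \eqref{annih}, commute $b(k)$ through $L$. The commutator gives the last term. What remains equals $(h_qLU_c(x+y)\Psi)(x)$ at $x_1=x$. Apply \eqref{point} to the antisymmetric vector $U_c(x+y)\Psi$ and integrate using \eqref{U}. This gives the first bound. The Cauchy--Schwarz inequality in $k$ gives the second.
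\end{proof}

Put $V_K=(1-\vartheta(K\cdot))V$. The second estimate below is related to the commutator bounds of \cite{LaS}.

\begin{lemma}[Coulomb force]\label{lem:coul}
Let $h\in C_c^\infty$ and $\mathcal V=N^{-1}\sum_{j\ge2}V(x_1-x_j)$. For $1\le K\le1/\hbar$,
\[
\|[\mathcal V,h(p)]\Psi\|\lesssim\hbar,\qquad\|[V-V_K,h(p)]\|_{\fS^1}\lesssim N\hbar/K .
\]
\end{lemma}

\begin{proof}
Let $C_y=\hbar^{-1}[V(\cdot-y),h(p)]$. Since $|V(x)-V(x')|\le|x-x'|/(|x||x'|)$, its kernel obeys $\|C_y(x,\cdot)\|_2\lesssim\sqrt N|x-y|^{-2}$. Decomposing into rank-one operators gives
\[
\|C_y^*C_{y'}\|_{\fS^1}\lesssim N\int|x-y|^{-2}|x-y'|^{-2}\dd x\lesssim\frac N{|y-y'|}.
\]
By scaling, $\|C_y\|_{\fS^2}=C\hbar^{-2}$. Now expand the square and use \eqref{pauli} and Lemma~\ref{lem:apriori}.

For $V'=V-V_K$, the rows and columns of the kernel gain a factor $\langle Kx\rangle^{-2}$. Choose $\tilde h\in C_c^\infty$ with $\tilde hh=h$, and write $[V',h]=\tilde h[V',h]+[V',\tilde h]h$. The rank-one decomposition bounds the trace norm by $CN\hbar\int|x|^{-2}\langle Kx\rangle^{-2}\dd x$.
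\end{proof}

\begin{lemma}[Large momenta]\label{lem:tight}
Let $u(x)$ be a matrix-valued Schwartz function, $q\ge1$, and $T=(1-\vartheta(p/q))u(x)$. Then $\|T\Psi\|+\|D_S[T]\Psi\|\lesssim q^{-1/8}$. Only a bound on $N^{-1}\ip\Psi{H\Psi}$ is needed.
\end{lemma}

\begin{proof}
To bound $T\Psi$ and $TSR\Psi$ we may assume that $u$ is scalar. With $R_0=(\sigma\cdot p-i\lambda)^{-1}$,
\[
uR=R_0u+R_0\,\sigma\cdot(uA-i\hbar\nabla u)R .
\]
The Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Simon} bounds the $\fS^4$ norm of $(1-\vartheta(p/q))R_0uA$ by $C(N/q)^{1/4}\|uA\|_4$. Hence $\lambda\|TR\Psi\|\lesssim\lambda/q+q^{-1/4}$.

Use $1=SR-i\lambda R$ with $\lambda=q^{1/2}$ to get $\|T\Psi\|\lesssim q^{-1/4}$. The same identity then gives $\|TSR\Psi\|\lesssim\min(\lambda^{-1/2},q^{-1/4})$ for all $\lambda$. Apply \eqref{DS}.
\end{proof}

Finally, the following consequence of \eqref{DS} handles the radiation of the other particles.

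\begin{lemma}\label{lem:other}
Suppose that $|\ip{\Phi'}{T\Phi}|\le\delta\|(1+\cE)^{1/2}\Phi'\|\|\Phi\|$ for all $\Phi,\Phi'$ that are antisymmetric in the particles other than $2$, or that this holds for $T^*$. Then $|\ip{\Psi'}{D_{S_2}[T]\Psi}|\lesssim\delta$.
\end{lemma}

\begin{proof}
If $L$ is of type $(\ell,\ell')$, then $\|(1+\cE)^{1/2}L_2\Psi'\|\lesssim\ell+\ell'\hbar^4\Lambda^{3/2}$. Combine this with $\|S_2R_2\Psi\|\lesssim\lambda^{-1/2}$ in \eqref{DS}.
\end{proof}

\section{Elimination of the High-Frequency Photons}\label{sec:hard}

Write $\dot T=\ih[H,T]$ and
\[
\form T=\limsup_{N\to\infty}\ \sup_{\Psi,\Psi'\in\cB}|\ip{\Psi'}{T\Psi}| .
\]
Between antisymmetric vectors, $T$ may be replaced by its average over the particle labels. Let $\Op$ denote quantization with $x$ to the left of $p$. The aim of this section is the following result.

\begin{proposition}\label{prop:key}
Let $X=g(x)h(p)$ with $\hat g,h\in C_c^\infty$, and let $\varepsilon>0$. There are $a_*,K\ge1/\varepsilon$, a cutoff $0\le\chi\le1$ equal to $1$ near $\operatorname{supp}h$, and operators $G$ such that $\form G+\form{\dot X+\dot G-F}\le\varepsilon$, where
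\begin{multline}\label{F}
F=\chi(p)\Op\Big[\vartheta(A_K/a_*)\,\hat v_l(p-A_K)\big(h\,\partial_lg+g\,\nabla A_{2K,l}\cdot\nabla h\big)\Big]\\
-g(x_1)\nabla V_K(x_1-x_2)\cdot\nabla h(p_1).
\end{multline}
\end{proposition}

We choose three large parameters in the order $Q$, $a_*$, $K$, and then take $N$ large. We assume $\operatorname{supp}h\subset\{|p|\le Q\}$ and put
\[
A_<=A_{Q/\hbar},\qquad A_>=A-A_<,\qquad S_<=\sigma\cdot(p-A_<),\qquad\chi=\vartheta(\cdot/10Q).
\]
Let $R_<$ be the resolvent of $S_<$. In Sections~\ref{ssec:calc} and~\ref{ssec:below}, constants may depend on $Q$ and $a_*$, but not on $K$ or $N$. We write $T\approx T'$ if $\form{T-T'}\lesssim K^{-1/4}$.

\subsection{A symbolic calculus}\label{ssec:calc}
A \emph{symbol} is a function $m(k,a,p)$ with values in triples of $2\times2$ matrices. It is supported in $\hbar|k|\le2Q$, $|a|\le2a_*$, $|p|\le4Q$. Each of its derivatives in $(a,p)$ is bounded uniformly in $k$, $K$ and $N$. Define
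\[
Y^-[m]=\chi(p)g(x)\int e^{ik\cdot x}\Op[m(k,A_K(x),p)]\cdot b(k)\dd k .
\]
Define $Y^+[m]$ in the same way with $e^{-ik\cdot x}$ and $b^*(k)$. For matrix-valued $m(a,p)$, put $Y^0[m]=\chi g\Op[m(A_K,p)]$. Here $g$ may be any fixed Schwartz function.

Expand $m$ in a Fourier series in $(a,p)$. Each of these operators becomes a series of terms
\begin{equation}\label{term}
h_1(p)\,g(x)\,e(A_K(x))\,U(x)\,h_2(p),
\end{equation}
multiplied by constant matrices. Here $e,h_1,h_2\in C_c^\infty$, the $h_i$ are supported in $|p|\le20Q$, and $U$ is $U_c$, $U_c^*$ or $1$. The coefficients decrease rapidly, while all our bounds grow polynomially in the summation index. It therefore suffices to estimate single terms.

Put $v=p-a$. Let $v'=v+\hbar k$ for $Y^-$, $v'=v-\hbar k$ for $Y^+$, and $v'=v$ for $Y^0$.

\begin{lemma}\label{lem:calc}
For $Y=Y^\pm,Y^0$ and every symbol $m$,
\begin{gather*}
\omega(S_<)Y[m]\approx Y[\omega(v')m],\qquad Y[m]\omega(S_<)\approx Y[\omega(v)m],\\
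D_{S_<}[Y[m]]\approx Y[m^\sharp],\qquad m^\sharp:=\frac{(\sigma\cdot v')m+m(\sigma\cdot v)}{\omega(v')+\omega(v)} .
\end{gather*}
For $Y^0$, the same holds with $S$ in place of $S_<$.
\end{lemma}

\begin{proof}
The difference $S_<Y[m]-Y[(\sigma\cdot v')m]$ is a sum of terms $\sE Uh_2$, where
\[
\sE=-\sigma\cdot\big(i\hbar\chi\nabla(ge)+(A_<-A_K)\chi ge+[A_K,\chi]ge\big).
\]
The difference $Y[m]S_<-Y[m(\sigma\cdot v)]$ is a sum of terms $\chi gw^{-1}eU\sE'$, where $\sE'=w(A_Kh_2-h_2A_<)\cdot\sigma$. Here and below we discard commutators of $U$ with functions of $A_K$, whose norm is $O(\hbar^4K^3)$.

Let $L$ be of type $(\ell,\ell)$. By \eqref{pauli}, \eqref{HS} and Lemma~\ref{lem:field}, the vectors $\sE^*L\Psi$ and $\sE'L\Psi$ have norm $\lesssim\ell/K$ for large $N$. By \eqref{annih} and \eqref{U}, the vectors $Uh_2L\Psi$ and $U^*\chi L\Psi$ have norm $\lesssim\ell$. So both differences are $O(1/K)$ as forms, even between resolvents.

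Let $r=(\sigma\cdot v-i\lambda)^{-1}$ and $r'=(\sigma\cdot v'-i\lambda)^{-1}$. Apply the two identities to $r'm$ and $r'mr$, which are symbols of size $\lambda^{-1}$ and $\lambda^{-2}$. As forms on $\cB$,
\[
R_<Y[m]=Y[r'm]+O(\lambda^{-2}/K),\qquad R_<Y[m]R_<=Y[r'mr]+O(\lambda^{-3}/K),
\]
and similarly for $Y[m]R_<$. Integrate against $\mu$ and $\nu$ respectively, and use \eqref{scalar}. For the first two claims, write $\omega(S_<)=1+\xi(S_<)S_<$ and treat the factor $S_<$ first. The proof for $Y^0$ and $S$ is the same.
\end{proof}

We call $U=U_c$ or $U=U_c^*$ a \emph{small field} if $|c(k)|\lesssim|k|^{-1}$ and $c$ is supported in $2K\le|k|\le2Q/\hbar$. A small field commutes with $A_K$, and its commutators with $A(x')$ and $A_<(x')$ are $O(\hbar^2)$. By \eqref{annih} and \eqref{U},
\begin{equation}\label{small0}
\|Uh_2\Psi\|\lesssim1/K .
\end{equation}

\begin{lemma}\label{lem:small}
Let $U$ be a small field and $\Xi(x)=U(x)\Psi$. Let $\fn\ge0$ be a function of $A$ with $\fn^2\lesssim1+\cE$. Then
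\begin{equation}\label{small1}
\big\|\fn\,\|w|\Xi|\|_{L^r_x}\big\|_{L^2(\cQ)}\lesssim\begin{cases}K^{-1/4},&r=4,\\1,&r=6.\end{cases}
\end{equation}
If $L$ is of type $(\ell,\ell)$ and $T\in\{1,S,S_<\}$, then
\begin{equation}\label{small2}
\|w^2Uh_2TL\Psi\|\lesssim\ell K^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{U} to $\Psi$ and to $b(k)\Psi$, and use $\|\cE\Psi\|\lesssim1$. This gives
\[
\int\|(1+\cE)^{1/2}w\Xi\|^2\dd x\lesssim K^{-2}+\hbar^2,\qquad\int\|(1+\cE)^{1/2}\nabla(w\Xi)\|^2\dd x\lesssim1 .
\]
Now \eqref{small1} follows from the Gagliardo--Nirenberg--Sobolev inequality in each fibre and H\"older's inequality on $\cQ$.

For \eqref{small2}, absorb $p$ into $h_2$. Then $T$ is $1$ or a component of $A$ or $A_<$. For fixed $x$, commute $U(x)$ through $TL$. By \eqref{point}, the fibre norm at $x$ is at most $C\ell w^2(1+\overline T)(|\Xi|+\hbar^2|\Psi|)$. Use H\"older's inequality and \eqref{small1} with $\fn=1+\|wT\|_4$.
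\end{proof}

\subsection{Photons up to the Compton scale}\label{ssec:below}

\begin{lemma}\label{lem:below}
There is an operator $G_0\approx0$, a rapidly convergent series of terms \eqref{term} with small fields, such that
\[
\form{\dot X+\dot G_0-\ih[\omega(S)-\omega(S_<),X+G_0]-F}\le C_Q/a_*+CK^{-1/4},
\]
where $C_Q$ does not depend on $a_*$ or $K$.
\end{lemma}

\begin{proof}
\step1{The derivative of $X$}
By Lemma~\ref{lem:coul} and \eqref{pauli}, the Coulomb term is $\approx$ the last term of \eqref{F}. The kinetic term is $D_{S_<}[T]$, where
\[
T=\ih[S_<,X]=(\sigma\cdot\nabla g)h-g\,\ih[\sigma\cdot A_<,h]=\chi T .
\]
By \eqref{DS2} and \eqref{HS},
\begin{multline}\label{largeA}
N^{-1}\big\|D_{S_<}[\chi(1-\vartheta(A_K/a_*))T]\big\|_{\fS^1}\\
\le C_Q(1+\|wA_<\|_4)\frac{\|wA_K\|_4}{a_*}(1+\|w\nabla A_<\|_2).
\end{multline}
By Lemmas~\ref{lem:apriori} and~\ref{lem:field}, this part contributes at most $C_Q/a_*$.

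The rest of $T$ is a sum of operators $Y^0$ and of $Y^\pm[m_\pm]$, where
\[
m_\pm=ic_0\,\vartheta(a/a_*)\,\kappa(k/\Lambda)\,\vartheta(\hbar k/Q)\,\frac{h(p\mp\hbar k)-h(p)}{\hbar|k|}\,\sigma .
\]
Apply Lemma~\ref{lem:calc}, and note that
\begin{equation}\label{spin}
(\sigma\cdot v')\sigma_l+\sigma_l(\sigma\cdot v)=2v_l\mp\hbar(\sigma\cdot k)\sigma_l .
\end{equation}
The terms $Y^0$ and $Y^\pm[\vartheta(k/2K)m_\pm^\sharp]$ give the first term of \eqref{F}, up to $o(1)$. It remains to cancel $Y^\pm[m'_\pm]$, where $m'_\pm=(1-\vartheta(k/2K))m_\pm^\sharp$.

\step2{The normal form}
On the support of a symbol, $v$ and $v'$ stay in a fixed ball, on which $|\hat v|\le1-c$. Hence
\[
d_\pm:=\frac{\omega(v')-\omega(v)}\hbar\pm|k|\quad\text{satisfies}\quad|d_\pm|\ge c|k| .
\]
Put $n_\pm=im'_\pm/d_\pm$ and $G_0=Y^+[n_+]+Y^-[n_-]$. For every multi-index $\alpha$, $|k|^{1+|\alpha|}\partial_k^\alpha n_\pm$ is a symbol. So the fields in $G_0$ are small, and $G_0\approx0$ by \eqref{small0}.

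We drop the signs from the notation. Since $idn=-m'$, it suffices to prove
\begin{equation}\label{four}
\begin{aligned}
\ih[\omega(S_<),Y[n]]&\approx Y\big[\ih(\omega(v')-\omega(v))n\big],&\ih[\mathcal V,Y[n]]&\approx0,\\
\ih[N\cE,Y[n]]&\approx Y[\pm i|k|n],&\tfrac{iN}\hbar[\omega(S_2),Y[n]]&\approx0 .
\end{aligned}
\end{equation}

\step3{The kinetic term}
By \eqref{spin}, $n=n'+\hbar n''$, where $n''$ and $|k|n'$ are symbols and $n'$ is scalar in spin. Lemma~\ref{lem:calc} treats $\hbar n''$ directly.

For $n'$, the operator $\ih[S_<,Y[n']]$ equals $Y[\ih\sigma\cdot(v'-v)n']$ plus three kinds of terms. The first is $\sE w^2Uh_2$, where $\sE$ comes from $\chi\nabla(ge)$ or $\hbar^{-1}[A_<,\chi]ge$. The second comes from $\hbar^{-1}[A_<,h_2]$ and is the adjoint of a term of the same form. In both cases
\[
N^{-1/2}\|\sE\|_{\fS^2}\lesssim1+\|w\nabla A_K\|_2+\|w\nabla A_<\|_2 .
\]
By \eqref{DS}, \eqref{pauli} and \eqref{small2},
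\[
|\ip{\Psi'}{D_{S_<}[\sE w^2Uh_2]\Psi}|\lesssim K^{-1/4}\Big(1+\int\lambda^{-2}\dd\lambda\Big).
\]
The third kind comes from $\hbar^{-1}[A_<(x),U(x)]=O(\hbar)$ and is negligible by \eqref{DS2}. Finally, $(\sigma\cdot(v'-v))^\sharp=\omega(v')-\omega(v)$. So Lemma~\ref{lem:calc} gives the first relation in \eqref{four}.

\step4{The remaining terms}
The Coulomb commutator falls on $\chi$ or on $h_2$. Use Lemma~\ref{lem:coul} on that side and \eqref{small0} on the other.

Commuting $N\cE$ with $U$ gives exactly $Y[\pm i|k|n]$. We also have
\[
\ih[N\cE,e(A_K)]=\nabla e(A_K)\cdot\ih[N\cE,A_K]+O(\hbar^4K^3).
\]
The field $\ih[N\cE,A_K]$ has a bounded multiplier. It is estimated by \eqref{annih} and \eqref{U} on the left vector, while \eqref{small0} is used on the right.

By \eqref{bS}, the last operator in \eqref{four} is a sum of terms $D_{S_2}[\chi ge\,\sigma_2\cdot u(x_1-x_2)h_2]$. Here $\hat u$ is supported in $|k|\ge2K$ and $|\partial^\alpha\hat u|\lesssim|k|^{-1-|\alpha|}$. A dyadic decomposition gives $\|u\|_1\lesssim1/K$. Factoring $u$ into two $L^2$ functions gives $\|\chi ge\,u(\cdot-x_2)h_2\|_{\fS^1}\lesssim N/K$. Conclude by \eqref{pauli} and Lemma~\ref{lem:other}.
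\end{proof}

\subsection{Photons beyond the Compton scale}
It remains to remove $A_>$. We use the shells $q\le\hbar|k|<2q$, where $q=2^jQ\lesssim\hbar\Lambda$. Let $\chi_q=\vartheta(p/100q)$, and let $|m|_q$ be the supremum of $|m|$ on a shell. For a matrix-valued multiplier $m(k)$, define the creation field
\[
\sC[m]=c_0\int\frac{\kappa(k/\Lambda)(1-\vartheta(\hbar k/Q))}{|k|}\,m(k)\,\sigma\cdot b^*(k)\,e^{-ik\cdot x}\dd k .
\]
Thus $\sigma\cdot A_>=\sC[1]+\sC[1]^*$. Put
\[
\|\Phi\|_*=\big\|(1+\|wA\|_4+\|wA_<\|_4)\,\|w^{-1}|\Phi|\|_{L^4_x}\big\|_{L^2(\cQ)} .
\]

\begin{lemma}\label{lem:create}
Let $\Phi$ have momenta $|p_1|\le40Q$, and let $L$ be of type $(\ell,\ell')$. Let $T$ be $1$ or a component of $A$. With a constant independent of $Q$,
\[
|\ip{\Psi'}{L\,\sC[m]\,T\Phi}|\lesssim\hbar\sum_q\big(\ell q^{1/2}+\ell'\hbar q^2\big)|m|_q\ \|\Phi\|_* .
\]
For $T=1$, the norm $\|\Phi\|$ suffices.
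\end{lemma}

\begin{proof}
Consider one shell, and move $b^*(k)$ through $L$ onto $\Psi'$. The commutator contributes at most $C\ell'\hbar^4(q/\hbar)^2|m|_q\|T\Phi\|$. In the main term, use $Te^{-ik\cdot x}\Phi=T\chi_qe^{-ik\cdot x}\Phi$. Up to spin matrices, it becomes
\[
\int\big\langle(\chi_qTL^*U_c(x)\Psi')(x),\Phi(x)\big\rangle\dd x,\qquad\|c\|_\infty\lesssim\frac\hbar q|m|_q .
\]
Apply \eqref{point}, H\"older's inequality and \eqref{U}.
\end{proof}

Let $s=-\hbar\sigma\cdot k$ and $\hat r=(s-i\lambda)^{-1}$. Let $\Pi=p-A$, and let $\mathsf c[m]=\sigma_l[A_l(x),\sC[m]]$, which is a constant matrix. A direct computation gives
\begin{align}
S\,\sC[m]&=\sC[sm]+\sigma_l\sC[m]\Pi_l-\mathsf c[m],\label{SC}\\
R\,\sC[m]&=\sC[\hat rm]-R\sigma_l\sC[\hat rm]\Pi_l+R\,\mathsf c[\hat rm].\label{RC}
\end{align}
By \eqref{bS}, $|\mathsf c[m]|\lesssim\hbar^2\sum_qq^2|m|_q$, and $\mathsf c[m]=0$ if $m$ is odd in $k$. The even part of $\hat r$ is $i\lambda/(\hbar^2|k|^2+\lambda^2)$. Hence, for bounded even scalar $m$,
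\begin{equation}\label{sums}
\sum_qq^{1/2}|\hat rm|_q\lesssim(Q+\lambda)^{-1/2},\quad\hbar\sum_qq^2|\hat rm|_q\lesssim\tau,\quad\int|\mathsf c[\hat rm]|\frac{\mathrm d\lambda}\lambda\lesssim\hbar\tau .
\end{equation}

\begin{lemma}\label{lem:above}
Let $Y$ be $X$, $X^*$, or a term \eqref{term} with a small field. There are operators $G_Y$ with $\form{G_Y}=0$ and
\[
\form{\ih(\omega(S)-\omega(S_<))Y+\dot G_Y}\le\epsilon_Y .
\]
For $X$ and $X^*$ we have $\epsilon_Y=CQ^{-1/4}$, with $C$ independent of $Q$. Otherwise $\epsilon_Y=C_{Q,a_*}K^{-1/4}$.
\end{lemma}

\begin{proof}
For small $\hbar$, both $X$ and $X^*$ have the form \eqref{term} with $e=U=1$ and with $h_1,h_2$ independent of $Q$. In that case put $\Xi(x)=\Psi$ and $\epsilon=1$. Otherwise put $\Xi(x)=U(x)\Psi$ and $\epsilon=K^{-1/4}$, and let constants depend on $Q$ and $a_*$.

Call a vector \emph{admissible} if its scalar product with every $\Psi'\in\cB$ is at most $\hbar(C\epsilon Q^{-1/4}+o(1))$. Let $\Phi=Y\Psi$ and $k_\hbar(x)=\hbar^{-3}\langle x/\hbar\rangle^{-20}$. By \eqref{point}, $|\Phi|\lesssim k_\hbar*(|g||\Xi|)$. So $\|\Phi\|_*\lesssim\epsilon$ by \eqref{small1}.

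In Steps 1--3 we prove that
\begin{equation}\label{goal}
(\omega(S)-\omega(S_<))\Phi+\sC[\xi(s)]\Phi\quad\text{is admissible.}
\end{equation}

\step1{A local parametrix}
Choose a cutoff $h_0$ with $h_0h_1=h_1$, supported in $|p|\le40Q$. Let
\[
r(x,p)=(\sigma\cdot(p-A_<(x))-i\lambda)^{-1},\qquad Z=h_0(p)\Op[rh_0].
\]
The kernels of $Z$ and $pZ$ are bounded by $C\lambda^{-1}k_\hbar(x-x')$, uniformly in $A$. We have $(S_<-i\lambda)Z\Phi=\Phi+\hbar\sE\Phi$, where
\[
\sE=h_0\Op[-i(\sigma\cdot\nabla_xr)h_0]-\hbar^{-1}[\sigma\cdot A_<,h_0]\Op[rh_0]=\chi_Q\sE .
\]
Apply $R$ and $R_<$ to this identity and subtract. By \eqref{scalar},
\begin{equation}\label{split}
(\omega(S)-\omega(S_<))\Phi=-\int\nu\,R\,\sigma\cdot A_>Z\Phi\dd\lambda+\hbar\int\nu\,(R-R_<)\sE\Phi\dd\lambda .
\end{equation}

We show that the last term is $o(\hbar)$ against $\Psi'$. Constants in this argument may depend on $Q$. In each fibre,
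\[
\|w^{-1}|\sE\Phi|\|_{3/2}\lesssim\lambda^{-1}\|w\nabla A_<\|_2\,\|w|\Xi|\|_6 .
\]
By \eqref{small1}, this is $O(\lambda^{-1})$ in $L^2(\cQ)$. Let $\zeta(x)=w(x)|(\chi_Q(R-R_<)^*\Psi')(x)|$. By \eqref{point}, $\|\zeta\|_\infty\lesssim\lambda^{-1}|\Psi'|$. For $T=\chi_Qw$ we have
\[
(R-R_<)T=R\,\sigma\cdot A_>TR_<-(R-R_<)[S_<,T]R_< .
\]
By \eqref{pauli}, \eqref{HS} and Lemma~\ref{lem:field}, $\|\zeta\|_2$ is therefore $O(\lambda^{-2}(\tau+\hbar))$ in $L^2(\cQ)$. By interpolation, $\|\zeta\|_3$ is $o(1)\lambda^{-5/3}$ in $L^2(\cQ)$. H\"older's inequality and $|\nu|\le\lambda$ prove the claim.

\step2{Absorption}
Consider the part $\sC[1]^*$ of $\sigma\cdot A_>$ in \eqref{split}. Write $\sC[1]^*=\sum_q(\hbar/q)\sigma\cdot U_q$, where $U_q$ is an annihilation field whose multiplier is bounded and supported in the shell $q$.

We use $\nu R=\mu(1-SR)$. The kernel of $\int\mu Z\dd\lambda=h_0\Op[\xi(\sigma\cdot(p-A_<))h_0]$ is bounded by $Ck_\hbar$. So the contribution of $1$ is estimated like that of $SR$ at $\lambda=1$. It suffices to show that
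\begin{equation}\label{abs}
|\ip{\chi_q(SR)^*\Psi'}{U_qZ\Phi}|\lesssim\lambda^{-5/4}q^{3/4}(\epsilon+o(1)),
\end{equation}
because $\sum_qq^{-1/4}\lesssim Q^{-1/4}$.

We have $(Z\Phi)(x)=\int\mathcal K(x,x')U(x')(h_2\Psi)(x')\dd x'$, where $\mathcal K$ is a function of $A_<$ and $A_K$. It is bounded by $C\lambda^{-1}k_\hbar(x-x')$, and so is its derivative under bounded variations of $A_<$.

Move $U_q(x)$ onto $\Psi$, and move $U(x')$ to the left vector. The commutators of $U_q$ with $A_<$ and $U$ vanish unless $q\lesssim Q$, and are then $O(\hbar)$. Those of $U$ with $A_<$ are $O(\hbar^2)$. Together they contribute $o(1)\lambda^{-3/2}$. By \eqref{annih}, $\|U_q(x_1+y)h_2\Psi\|\lesssim1$ for all $y$. So the main term is at most
\[
C\lambda^{-1}\sup_y\|U(x_1+y)^*\chi_q(SR)^*\Psi'\| .
\]

If $U=1$, this is $O(\lambda^{-3/2})$. Otherwise, by \eqref{U}, we may assume that $U^*$ is an annihilation field, at the cost of $O(\hbar\lambda^{-1/2})$ in the last norm. Split it into dyadic pieces $|k|\sim K'\ge K$. By \eqref{annih} and Lemma~\ref{lem:apriori}, the norm is at most
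\[
C\sum_{K'}\min\big\{q^{3/2}/K',\,(K'/\lambda)^{1/2}\big\}+C\hbar^2\lambda^{-1}\lesssim q^{3/4}(\lambda K)^{-1/4}.
\]
This proves \eqref{abs}.

\step3{Emission}
Apply \eqref{RC} with $m=1$ to $\int\nu R\,\sC[1]Z\Phi\dd\lambda$. By Lemma~\ref{lem:create} and \eqref{sums}, the last two terms of \eqref{RC} contribute at most
\[
C\epsilon\hbar\int\big((Q+\lambda)^{-1/2}+\tau\lambda^{-1}\big)\frac{\mathrm d\lambda}\lambda+C\hbar\tau .
\]
They are therefore admissible. In the first term, write
\[
Z\Phi=\tfrac i\lambda(\Phi-Z'\Phi),\qquad Z'=h_0\Op[\sigma\cdot(p-A_<)rh_0].
\]
By H\"older's inequality, $\|Z'\Phi\|\lesssim\lambda^{-1}\|\Phi\|_*$. So $\int\mu\,\sC[\hat r]Z'\Phi\dd\lambda$ is admissible for the same reason. What is left is $\int\mu\,\sC[\hat r]\Phi\dd\lambda=\sC[\xi(s)]\Phi$. This proves \eqref{goal}.

\step4{The dressing}
The vector $\sC[\xi(s)]\Phi$ need not be admissible, and we cancel it. Let $Y'$ be $Y$ with the additional cutoff $\vartheta(\hbar^{3/4}k)$ in $U$, and let $Y'=Y$ if $U=1$. By \eqref{annih} and \eqref{U}, $\|(Y-Y')\Psi\|\lesssim\hbar^{3/4}$. Since $(\hbar\Lambda)^{1/2}\hbar^{3/4}\to0$, Lemma~\ref{lem:create} shows that $\sC[\xi(s)](Y-Y')\Psi$ is admissible. Define
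\[
\Gamma=\sC[m],\qquad m=\frac{\xi(s)}{\omega(s)+\hbar|k|},\qquad G_Y=\Gamma Y' .
\]
The denominator is the energy of the photon plus that of the recoiling particle, so $|m|_q\lesssim1/q$. The proof of Lemma~\ref{lem:create} gives
\begin{equation}\label{Gamma}
\|\chi_Q\Gamma^*\Phi'\|\lesssim\hbar Q^{-1/2}\|\cE^{1/2}\Phi'\|
\end{equation}
whenever $\Phi'$ is antisymmetric, except possibly in particle $2$. In particular $\form{G_Y}=0$. Now
\begin{multline*}
[H,G_Y]=\big(\omega(S)\Gamma+[N\cE,\Gamma]\big)Y'-\Gamma Y'\omega(S)+\Gamma[N\cE,Y']\\
+\Gamma[\mathcal V,Y']+\sum_{j\ge2}[\omega(S_j),\Gamma Y'].
\end{multline*}

For the first term, write $\omega(S)=1+\xi(S)S$ and apply \eqref{SC}. The resulting terms $\xi(S)\sigma_l\sC[m]\Pi_lY'\Psi$ and $\xi(S)\mathsf c[m]Y'\Psi$ are admissible by Lemma~\ref{lem:create} and $|\mathsf c[m]|\lesssim\hbar\tau$. The multiplier $sm$ is bounded, even and scalar. Hence \eqref{RC} and \eqref{sums}, integrated against $\mu$, replace $\xi(S)\sC[sm]$ by $\sC[\xi(s)sm]$ with an admissible error. Also $[N\cE,\Gamma]=\sC[\hbar|k|m]$. So the first term, applied to $\Psi$, is $\sC[\xi(s)]Y'\Psi$ plus an admissible vector. It remains to show that the other four terms are admissible.

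\step5{The other terms}
We have $\|Y'\omega(S)\Psi\|\lesssim\epsilon$. This follows from $\omega(S)=1+S\xi(S)$ and \eqref{small2}, or from \eqref{HS} if $U=1$. The computation in Step 4 of Lemma~\ref{lem:below}, with $\|\cE\Psi\|\lesssim1$, gives $\|[N\cE,Y']\Psi\|\le C_K\hbar$. By \eqref{Gamma}, the second and third terms are admissible.

For the last two terms we may expand $U$ in $k$ and let $b(k)$ act on the right vector, or on the left one if $U$ creates. This costs the $L^2$ norm of its multiplier, which is $O(\hbar^{-3/8})$. Expanding $\Gamma$ in the same way costs $O(\hbar^{-1/2})$. Two annihilation operators on one vector are controlled by $\|\cE\Psi\|$. Constants may now depend on $Q$.

In the Coulomb term, replace $\mathcal V$ by $V=V(x_1-x_2)$ and write
\[
\Gamma[V,Y']=\Gamma\chi_Q[V,Y']+\Gamma(1-\chi_Q)VY' .
\]
By scaling, $\|[V,h_i]\|_{\fS^2}\lesssim\hbar^{-1}$ and $\|(1-\chi_Q)Vh_1\|_{\fS^1}\lesssim\hbar^{-1}$. The second operator is trace class because it does not see the low frequencies of $V$, and because $u(x)h_1(-i\nabla)\in\fS^1$ when $\langle x\rangle^2u\in L^2$ \cite[Theorem 4.5]{Simon}. By \eqref{pauli} and \eqref{Gamma}, the two parts are bounded by
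\[
C\hbar\cdot N^{-1/2}\hbar^{-1}\cdot\hbar^{-3/8}\qquad\text{and}\qquad C\hbar^{-1/2}\cdot N^{-1}\hbar^{-1}\cdot\hbar^{-3/8}.
\]
Both are $O(\hbar^{9/8})$.

By symmetry and \eqref{bS}, the last term is at most $\hbar$ times a sum of forms $D_{S_2}[T]$. Up to spin matrices,
\[
T=u_\Gamma(x_1-x_2)Y'\qquad\text{or}\qquad T=\Gamma h_1ge\,u(x_1-x_2)h_2 .
\]
Here $\|u\|_2\lesssim\hbar^{-3/8}$ and $u_\Gamma(x)=\hbar^{-2}u_1(x/\hbar)$. The Fourier transform of $u_1$ is a symbol of order $-2$ that vanishes near the origin, uniformly in $N$. So $\|\langle x\rangle^2u_1\|_2\lesssim1$ and $\|u_\Gamma h_1\|_{\fS^1}\lesssim\hbar^{-2}$. By \eqref{pauli} and \eqref{Gamma}, both operators $T$ satisfy the hypothesis of Lemma~\ref{lem:other} with $\delta\lesssim\hbar^{5/8}$. The last term is thus $o(\hbar)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $Y$ run over $X$ and the terms of $G_0$, and put $G=G_0+\sum_Y(G_Y+G_{Y^*}^*)$. The adjoint of a term \eqref{term} with a small field has the same form. Lemmas~\ref{lem:below} and~\ref{lem:above} give
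\[
\form G+\form{\dot X+\dot G-F}\le CQ^{-1/4}+C_Q/a_*+C_{Q,a_*}K^{-1/4}.
\]
Choose $Q$, then $a_*$, then $K$.
\end{proof}

\section{Semiclassical Limit: Proofs of Theorems~\ref{thm:weak} and~\ref{thm:main}}\label{sec:limit}

Write $\|\Phi\|_H=\|(1+H/N)^{1/2}\Phi\|$. Real products $\varphi=gh$ with $\hat g,h\in C_c^\infty$ span a dense subspace of $C_0(\rr^6)$, and $\|g(x)h(p)-\mathsf T(gh)\|\to0$. For such $\varphi$ we use $g(x)h(p)$ in the definition of $M(\varphi)$.

\step1{Limit points}
Let $\|\Phi_N\|=1$ and $\|\Phi_N\|_H\lesssim1$. Fix an orthonormal basis $(\gamma_l)\subset\mathcal G$ of the transverse $L^2$ fields. Apply the coherent-state resolution of the identity to all particles and to the span of finitely many $\gamma_l$. This defines a random empirical measure and random amplitudes $\beta_l$. Their joint moments differ from those in Definition~\ref{def:conv} by $o(1)$, and $\mathbb E\sum_l|\beta_l|^2\le\ip{\Phi_N}{\cE\Phi_N}+o(1)$.

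By tightness and a diagonal argument, a subsequence converges to a random pair $(\ff,\beta)$ with
\begin{equation}\label{lscfield}
\mathbb E\|\beta\|_2^2\le\liminf\ip{\Phi_N}{\cE\Phi_N}.
\end{equation}
By \eqref{U}, the convergence extends to all compactly supported transverse $\gamma\in L^2$. For $\varphi\ge0$, \eqref{pauli} gives $\|M(\varphi)\|\le f_{\max}\iint\varphi+o(1)$. So $(\ff,\beta)$ is almost surely a classical state.

The operators $M(gh)$ and $W(\gamma)$, and their adjoints, are uniformly bounded for $\|\cdot\|_H$. For $M(gh)$, all summands but one commute with $\omega(S_1)$, and all but two commute with $V(x_1-x_2)$. The exceptional ones contribute $O(N^{-1}\hbar^{-1/2})$. For $W=W(\gamma)$, use \eqref{DS} and
\begin{equation}\label{shift}
\begin{gathered}
W^*b(k)W=b(k)+\frac{i\hbar|k|}N\gamma(k),\qquad W^*AW=A+\frac\hbar Nu,\\
u(x)=2c_0\operatorname{Re}\int i\kappa(k/\Lambda)\gamma e^{ik\cdot x}\dd k .
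\end{gathered}
\end{equation}

\step2{Low-frequency observables and the energy}
Fix $K$. The convergence in Definition~\ref{def:conv} persists if we insert one factor of the form \eqref{F}, averaged over the particles. Its limit is the integral of its symbol against $\ff$, or against $\ff\otimes\rho$, with $A$ replaced by $A_\beta$. We check this for the two terms of \eqref{F}.

In the first term, separate the variable $p$ by a Fourier series. Then freeze $A_K$ and $\nabla A_{2K}$ on a fine finite partition of unity in $x$. By \eqref{U}, these fields are Lipschitz in $x$ in mean square, uniformly in $N$. By \eqref{pauli}, the error tends to zero as the partition is refined and enlarged. The frozen factors $e(A_K(x))$ are Fourier integrals of Weyl operators. A linear factor $\phi(\gamma)$ equals $(W(\eta\gamma)-1)/(i\eta)$, up to a form of size $O(\eta)$.

In the second term, approximate $g(x_1)\nabla V_K(x_1-x_2)$ uniformly by sums of products of test functions. Lemma~\ref{lem:tight} allows us to cut off the momentum of particle $2$. The same argument, applied to compactly supported minorants of $V$, gives
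\begin{equation}\label{lsccoul}
\mathbb E\int\rho\,V*\rho\le\liminf\ip{\Phi_N}{V(x_1-x_2)\Phi_N}.
\end{equation}

For the kinetic energy, let $m=\vartheta(a/a_*)h(p)$ with $0\le g,h\le1$. Then $\|SR\Phi_N\|\ge\|Y^0[m]SR\Phi_N\|$. The proof of Lemma~\ref{lem:calc} gives, in norm,
\[
Y^0[m]SR\Phi_N=Y^0\big[m\,\sigma\cdot v\,(\sigma\cdot v-i\lambda)^{-1}\big]\Phi_N+O(1/K).
\]
For $Y^0$ this needs only $\|\cE^{1/2}\Phi_N\|\lesssim1$. Up to $o(1)$, the squared norm of the main term is the expectation of an observable of the kind just treated. Its symbol is the scalar $g^2m^2|v|^2/(|v|^2+\lambda^2)$. Let $N\to\infty$, then $K\to\infty$, and remove the cutoffs. By \eqref{scalar} and Fatou's lemma,
\begin{equation}\label{lsckin}
\mathbb E\iint\omega(p-A_\beta)\ff\le\liminf\ip{\Phi_N}{\omega(S)\Phi_N}.
\end{equation}

\step3{The equation for the field}
By \eqref{shift} and the resolvent expansion, as forms on $\cB$,
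\[
\dot W=\ih W(W^*HW-H)=iW\big(\phi(i|k|\gamma)-D_S[\sigma\cdot u]\big)+o(1).
\]
The same expansion shows that $W^*$ maps $\cB$ into the corresponding set with $e_*+1$ in place of $e_*$. By Lemma~\ref{lem:tight} and \eqref{DS2}, we may replace $u$ by $u\,\vartheta(p/q)$, with an error $O(q^{-1/8})$. Next insert $\vartheta(A_K/a_*)$ as in \eqref{largeA}, and apply Lemma~\ref{lem:calc}. Choose $q$, $a_*$, $K$ large, in this order. Then $\form{\dot W-F_W}\le\varepsilon$, where
\[
F_W=iW\Big(\phi(i|k|\gamma)-\chi(p)\Op\big[\vartheta(A_K/a_*)\vartheta(p/q)\,u\cdot\hat v(p-A_K)\big]\Big).
\]

\step4{Products}
Let $O_1,\dots,O_n$ be operators $M(gh)$ or $W(\gamma)$. Given $e_*$, take $\varepsilon=1/e_*$. Let $G_i$ and $F_i$ be the operators from Proposition~\ref{prop:key} or Step 3, averaged over the particles, with $G_i=0$ for a Weyl operator.

For large $N$, we have $\|F_i\Phi\|+\|F_i^*\Phi\|\le C\|\Phi\|_H$, with $C$ independent of $e_*$ and of the cutoffs. For \eqref{F}, this follows from the Hilbert--Schmidt norm of its first term and from Lemmas~\ref{lem:field} and~\ref{lem:coul}. In $F_W$, the symbol is bounded by $\|u\|_\infty$ and is smooth for fixed $K$. So its quantization satisfies the bound with $C=\|u\|_\infty+o(1)$.

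Let $\sP=\mathbf 1(H\le e_*N)$ and $\tilde O_i=\sP(O_i+G_i)\sP$. These operators are bounded. Since $\sP$ commutes with $H$, for large $N$
\[
\|\tilde O_i-\sP O_i\sP\|+\big\|\ih[H,\tilde O_i]-\sP F_i\sP\big\|\le2\varepsilon .
\]
Moreover $\|\tilde O_i\Phi\|_H\le C\|\Phi\|_H$ and $\|(\tilde O_i-O_i)\Phi\|\le Ce_*^{-1/2}\|\Phi\|_H$, and the same holds for the adjoints. Write $\langle\cdot\rangle_t$ for the expectation in $\Psi_{N,t}$. The Leibniz rule for $\tilde O_1\cdots\tilde O_n$ gives, for $s\le t\le T$ and large $N$,
\begin{equation}\label{liou}
\Big|\langle O_1\cdots O_n\rangle_t-\langle O_1\cdots O_n\rangle_s-\sum_i\int_s^t\langle O_1\cdots F_i\cdots O_n\rangle_{t'}\dd t'\Big|\le C_Te_*^{-1/2}.
\end{equation}
Thus the moments are asymptotically Lipschitz in time. By Step 1, along one subsequence $\Psi_{N,t}$ converges for all $t$. The limit laws $\mathbb P_t$ are weakly continuous in $t$.

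Let $N\to\infty$ in \eqref{liou} by Step 2, and then let $e_*\to\infty$. The cutoffs disappear by dominated convergence, because $\ff$ is bounded and $\mathbb E\|\nabla A_\beta\|_2^2\le2e_0$. We find that $\mathbb P_t$ solves the Liouville equation of the system
\begin{equation}\label{canon}
\begin{aligned}
\frac{\mathrm d}{\mathrm dt}\iint\varphi\ff&=\iint\big(\hat v\cdot\nabla_x\varphi+(\hat v_l\nabla A_{\beta,l}-\nabla V*\rho)\cdot\nabla_p\varphi\big)\ff,\\
\partial_t\beta&=-i|k|\beta+ic_0P^\perp\iint e^{-ik\cdot x}\hat v\,\ff\dd x\dd p,
\end{aligned}
\end{equation}
where $v=p-A_\beta$. The test functions are polynomials in the bounded variables $\iint\varphi\ff$, multiplied by characters of $\beta$. By approximation, all smooth cylindrical test functions are allowed.

\step5{Superposition}
We use the superposition principle \cite[Theorem 7.1]{AT}. Suppose that a weakly continuous curve of probability measures on $\rr^{\mathbb N}$ solves a continuity equation against smooth cylindrical functions. Suppose also that each component of the Borel vector field is integrable. Then the curve consists of the time marginals of a probability measure on integral curves of that field.

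We embed the classical states in $\rr^{\mathbb N}$ through countable dense families of products $gh$ and of fields $\gamma$. Applying the principle on each interval $[0,T]$ and concatenating, we obtain a random solution $(\ff,\beta)$ of \eqref{canon} with marginals $\mathbb P_t$. By \eqref{lscfield}, \eqref{lsccoul} and \eqref{lsckin}, $\mathbb E\,\cH(t)\le e_0$. In particular, $\cH\in L^1_{\rm loc}$ almost surely.

By density, \eqref{canon} holds for all $\varphi\in C_c^1$. Let $A^\eta$ be a spatial mollification of $A_\beta$, and test with $\varphi(x,p-A^\eta(t,x))$. As $\eta\to0$, we have $\nabla_{t,x}A^\eta\to\nabla_{t,x}A_\beta$ in $L^2_{\rm loc}$. Since $\ff$ is bounded, the limit is the Vlasov equation in \eqref{VM} for the functions \eqref{dict}.

The cutoff argument in Step 1 of Section~\ref{sec:ws} gives $\partial_t\rho+\nabla\cdot J=0$. Together with the equation for $\beta$, this gives Maxwell's equations. Theorem~\ref{thm:weak} is proved.

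\step6{Smooth data}
Under the hypotheses of Theorem~\ref{thm:main}, Theorem~\ref{thm:ws} identifies every subsequential limit with the classical solution. So the whole sequence converges, and the second moments give \eqref{c1}.

Each of the three parts of the energy is lower semicontinuous, and their sum is asymptotically at most $\bar\cH$. Hence each part converges. In particular $\langle\cE\rangle_t\to\|\beta_t\|_2^2$. Since also $\langle b\rangle_t\rightharpoonup\beta_t$ in $L^2$, this proves \eqref{c2}. Finally, \eqref{c3} follows from \eqref{U} applied to $b-\beta_t$, because $\Lambda\to\infty$ and $\tau\to0$.\qed

\appendix

\section{Wellposedness of the Many-Body Dynamics}\label{app:domain}

The operators $S_j$ are essentially self-adjoint on smooth compactly supported vectors with finitely many photons; see \cite[Section 2]{MS}. Let $H_{\rm p}$ be the form sum of $\sum_j\omega(p_j)$ and the Coulomb term. By Kato's inequality, its form domain is $H^{1/2}$. Let $H_0=H_{\rm p}+N\cE$.

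As in \cite{KMS}, we compare the square roots through resolvents. With $R_0=(\sigma\cdot p-i\lambda)^{-1}$,
\[
\omega(S)-\omega(p)=-\xi(S)\,\sigma\cdot A+\int\mu\,R\,(\sigma\cdot A)(\sigma\cdot p)R_0\dd\lambda .
\]
For fixed $N$ and $\Lambda$, this gives
\[
\|(\omega(S)-\omega(p))\Phi\|\lesssim\|\omega(p)^{1/4}(1+\cE)^{1/2}\Phi\|\lesssim\|(1+H_0)^{3/4}\Phi\| .
\]
By the Kato--Rellich theorem, $H$ is self-adjoint on $D(H_{\rm p})\cap D(\cE)$. A core is the algebraic tensor product of $D(H_{\rm p})$ with the finite-photon vectors built from $\mathcal G$.

The operators $T$ that we differentiate in time are at most quadratic in the unbounded fields. Both $T$ and $T^*$ are $\cE$-bounded and map this core into the form domain of $H$. We interpret $\ip{\Psi'}{[H,T]\Psi}$ as $\ip{H\Psi'}{T\Psi}-\ip{T^*\Psi'}{H\Psi}$. On the core, it can be computed term by term in the sense of forms. It is continuous in the graph norm of $H$, so our estimates extend to all of $\cB$.

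\section{Construction of Initial States}\label{app:data}

Consider a smooth datum $(\ff,\beta)$ with $\ff<f_{\max}$. By elliptic regularity, $A_\beta$ is smooth. Choose $\delta>0$ with $(1+2\delta)^3\|\ff\|_\infty<f_{\max}$. Take a real $u\in C_c^\infty((-\frac12-\delta,\frac12+\delta)^3)$ with $\sum_{n\in\mathbb Z^3}u(\cdot-n)^2=1$. The functions
\[
\hbar^{-3/4}u\big((x-y)/\sqrt\hbar\big)e^{i\eta\cdot x/\hbar},\qquad(y,\eta)\in(1+2\delta)\sqrt\hbar\,\mathbb Z^3\times2\pi\sqrt\hbar\,\mathbb Z^3,
\]
are orthonormal. Counting spin, there are $Nf_{\max}(1+2\delta)^{-3}$ of them per unit volume of phase space. We can therefore select $N$ orbitals $u_j$ whose centres $(y_j,\eta_j)$ stay in a compact set and have empirical measures converging to $\ff$.

Let $\Omega_N$ be the coherent state with $b(k)\Omega_N=\mathbf 1_{1/N\le|k|\le N}\beta(k)\Omega_N$. Put
\[
\Psi_N=(u_1\wedge\dots\wedge u_N)\otimes\Omega_N .
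\]
The variance of $M(\varphi)$ in a Slater determinant is $O(1/N)$, so $\Psi_N$ converges to $(\ff,\beta)$.

It remains to bound the energy. The field energy tends to $\|\beta\|_2^2$. The spatial densities are uniformly bounded, have uniformly bounded supports and converge weakly. Hence the direct Coulomb energy converges, and the exchange energy is nonpositive. By Jensen's inequality,
\begin{align*}
\ip{u_j\otimes\Omega_N}{\omega(S)\,u_j\otimes\Omega_N}&\le\big(1+\|S\,u_j\otimes\Omega_N\|^2\big)^{1/2}\\
&\le\omega(\eta_j-A_\beta(y_j))+\|(A-A_\beta)\,u_j\otimes\Omega_N\|+o(1).
\end{align*}
The mean of $A$ in $\Omega_N$ tends to $A_\beta$ in $L^2_{\rm loc}$, and its variance is $O(\tau^2)$. So the average over $j$ of the last norm tends to zero. Therefore $\limsup N^{-1}\ip{\Psi_N}{H\Psi_N}\le\bar\cH$, as Theorem~\ref{thm:main} requires.

\begin{thebibliography}{99}
\bibitem{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE \textbf{7} (2014), 1179--1234.
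\bibitem{AFH} Z. Ammari, M. Falconi, and F. Hiroshima, \emph{Towards a derivation of classical electrodynamics of charges and fields from QED}, arXiv:2202.05015.
\bibitem{AN} Z. Ammari and F. Nier, \emph{Mean field limit for bosons and infinite dimensional phase-space analysis}, Ann. Henri Poincar\'e \textbf{9} (2008), 1503--1574.
\bibitem{BP} I. Ben Porat, \emph{From the Maxwell--Schr\"odinger equation to the Euler--Maxwell equation in the semiclassical limit}, arXiv:2610.11199.
\bibitem{BGP} F. Bouchut, F. Golse, and C. Pallard, \emph{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoam. \textbf{20} (2004), 865--892.
\bibitem{Brenier} Y. Brenier, \emph{Convergence of the Vlasov--Poisson system to the incompressible Euler equations}, Comm. Partial Differential Equations \textbf{25} (2000), 737--754.
\bibitem{CS} L. Chen and S. Stegm\"uller, \emph{From many-body Schr\"odinger dynamics to magnetic Vlasov equation}, arXiv:2611.10583.
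\bibitem{CLS} J. J. Chong, L. Lafleche, and C. Saffirio, \emph{From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials}, J. Eur. Math. Soc. \textbf{26} (2024), 4923--5007.
\bibitem{CY} J. J. Chong and Z. You, \emph{A gauge-covariant semiclassical limit from the magnetic Hartree--Fock equation to the magnetic Vlasov--Poisson equation}, arXiv:2609.16511.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. \textbf{42} (1989), 729--757.
\bibitem{EKR} Y. Elskens, M. K.-H. Kiessling, and V. Ricci, \emph{The Vlasov limit for a system of particles which interact with a wave field}, Comm. Math. Phys. \textbf{285} (2009), 673--712.
\bibitem{FLS} S. Fournais, M. Lewin, and J. P. Solovej, \emph{The semi-classical limit of large fermionic systems}, Calc. Var. Partial Differential Equations \textbf{57} (2018), 105.
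\bibitem{GS} R. T. Glassey and W. A. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. \textbf{92} (1986), 59--90.
\bibitem{Golse} F. Golse, \emph{The mean-field limit for a regularized Vlasov--Maxwell dynamics}, Comm. Math. Phys. \textbf{310} (2012), 789--816.
\bibitem{KMS} M. K\"onenberg, O. Matte, and E. Stockmeyer, \emph{Existence of ground states of hydrogen-like atoms in relativistic QED I: The semi-relativistic Pauli--Fierz operator}, arXiv:0912.4223.
\bibitem{LaS} L. Lafleche and C. Saffirio, \emph{Strong semiclassical limits from Hartree and Hartree--Fock to Vlasov--Poisson equations}, Anal. PDE \textbf{16} (2023), 891--926.
\bibitem{Laz} D. Lazarovici, \emph{A particle approximation for the relativistic Vlasov--Maxwell dynamics}, arXiv:1602.07251.
\bibitem{Leo} N. Leopold, \emph{Derivation of the Maxwell--Schr\"odinger and Vlasov--Maxwell equations from non-relativistic QED}, arXiv:2411.07085.
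\bibitem{LeS} N. Leopold and C. Saffirio, \emph{Derivation of the Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges}, Forum Math. Sigma \textbf{14} (2026), e17.
\bibitem{LY} E. H. Lieb and H.-T. Yau, \emph{The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics}, Comm. Math. Phys. \textbf{112} (1987), 147--174.
\bibitem{LP} P.-L. Lions and T. Paul, \emph{Sur les mesures de Wigner}, Rev. Mat. Iberoam. \textbf{9} (1993), 553--618.
\bibitem{MS} T. Miyao and H. Spohn, \emph{Spectral analysis of the semi-relativistic Pauli--Fierz Hamiltonian}, J. Funct. Anal. \textbf{256} (2009), 2123--2156.
\bibitem{NS} H. Narnhofer and G. L. Sewell, \emph{Vlasov hydrodynamics of a quantum mechanical model}, Comm. Math. Phys. \textbf{79} (1981), 9--24.
\bibitem{Nelson} E. Nelson, \emph{Interaction of nonrelativistic particles with a quantized scalar field}, J. Math. Phys. \textbf{5} (1964), 1190--1197.
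\bibitem{OAI} OpenAI, \emph{Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{Rein} G. Rein, \emph{Global weak solutions to the relativistic Vlasov--Maxwell system revisited}, Commun. Math. Sci. \textbf{2} (2004), 145--158.
\bibitem{Shatah} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 685--696.
\bibitem{Simon} B. Simon, \emph{Trace ideals and their applications}, second ed., American Mathematical Society, 2005.
\bibitem{Spohn} H. Spohn, \emph{On the Vlasov hierarchy}, Math. Methods Appl. Sci. \textbf{3} (1981), 445--455.
\end{thebibliography}

\end{document}
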